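\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Proj}{\mathbb P}
\newcommand{\bN}{\mathbf N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\chX}{\check X}
\newcommand{\chY}{\check Y}
\newcommand{\chD}{\check D}
\newcommand{\hGamma}{\widehat\Gamma}
\newcommand{\frs}{\mathfrak s}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frg}{\mathfrak g}
\newcommand{\iu}{\mathrm i}
\newcommand{\amb}{{\rm amb}}
\newcommand{\res}{{\rm res}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Mir}{\operatorname{Mir}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
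\newcommand{\gr}{\operatorname{gr}}
\def\pair#1#2{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{The Gamma Structure and Periods of Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Iritani matched the Gamma structure on the quantum cohomology of a Calabi--Yau toric hypersurface with the Betti structure of its Batyrev mirror. We show that, up to scale, the Gamma structure is the only rational structure for which the ambient quantum cohomology comes from an integral variation of Hodge structure on an algebraic variety. For the Batyrev pairs of Ganatra, Hanlon, Hicks, Pomerleano and Sheridan, we identify it with the rational topological $K$-theory of the Fukaya category when the K\"ahler class is generic. For the same pairs we prove Hosono's conjecture: the period of every Lagrangian brane is the quantum central charge of its mirror complex.
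\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry predicts that the quantum cohomology of a Calabi--Yau manifold $Y$ carries a lattice, corresponding to the integral cycles on the mirror $\chY$. Gromov--Witten theory does not visibly provide one. Iritani \cite{Ir09} and Katzarkov--Kontsevich--Pantev \cite{KKP} proposed a formula for it. Put $d=\dim Y$, and let $L(\tau)$ be the fundamental solution of the quantum connection which is asymptotic to $e^{-\tau}$ at the large radius limit. To a topological $K$-class $E$ they attach the flat section
\begin{equation}\label{eq:s}
\frs(E)=(2\pi\iu)^{-d}L(\tau)\Bigl(\hGamma_Y\cup(2\pi\iu)^{\frac{\deg}{2}}\ch(E)\Bigr),
\qquad
\log\hGamma_Y=\sum_{k\ge2}(-1)^k(k-1)!\,\zeta(k)\ch_k(TY).
\end{equation}
These sections form the \emph{$\hGamma$-lattice}, and their $\Q$-span is the \emph{$\hGamma$-rational structure}. For toric hypersurfaces, Iritani \cite{Ir11} constructed a mirror isomorphism under which classes restricted from the toric variety correspond to vanishing cycles on Batyrev's mirror.

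That theorem concerns one mirror and one isomorphism, which is built from hypergeometric series. It leaves three questions open. Is the $\hGamma$-structure forced by the Gromov--Witten invariants? Is it the structure which the Fukaya category provides, as proposed in \cite{KKP}? Does it compute the period of a Lagrangian from its homological mirror, as Hosono \cite{Ho} conjectured? We answer these questions for toric hypersurfaces of dimension $d\ge3$. The hypotheses (A1)--(A3) below are spelled out in Section \ref{subsec:pairs}. The first says essentially that $Y$ is smooth.

\begin{theorem}[Theorem \ref{thm:unique}]\label{thm:intro1}
Assume {\rm (A1)}. Suppose that a polarizable variation of $\Z$-Hodge structure on an algebraic variety is locally isomorphic, as a filtered flat bundle, to the ambient quantum cohomology of $Y$. Then its rational structure is a scalar multiple of the $\hGamma$-rational structure.
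\end{theorem}

Thus every Hodge-theoretic mirror of $Y$ satisfies the rational Gamma conjecture on the ambient part, however the mirror was found. It also follows that, among these hypersurfaces, the genus zero invariants determine the odd Chern characters (Corollary \ref{cor:chern}).

Next, suppose that the Fukaya category of $(Y,\omega)$ is equivalent to the derived category of a Batyrev mirror $\chY_b$ over the Novikov field. The cyclic open-closed map then gives an isomorphism $\Phi$ from the de Rham cohomology of $\chY_b$ to the quantum cohomology of $Y$. The Betti lattice $K^*(\chY)$ of the former plays the role of the topological $K$-theory \cite{Bl} of the Fukaya category.

\begin{theorem}[Theorem \ref{thm:fukaya}]\label{thm:intro2}
Assume {\rm (A1)--(A3)} and let $\omega$ be generic. For any such equivalence, $\Phi$ carries $K^*(\chY)\otimes\Q$ onto the $\hGamma$-rational structure of the whole cohomology of $Y$. If $d$ is odd and $b$ is given by the usual mirror map, then $\Phi$ carries $K^1(\chY)$ onto the full $\hGamma$-lattice $\frs(K^0(Y))$.
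\end{theorem}

Here $\Phi$ is normalized by one constant for each parity. The pairs satisfying (A1)--(A3) are those for which Ganatra--Hanlon--Hicks--Pomerleano--Sheridan \cite{GHHPS} proved homological mirror symmetry. For their equivalence we also obtain the formula in the opposite direction.

\begin{theorem}[Theorem \ref{thm:hosono}]\label{thm:intro3}
Assume {\rm (A1)--(A3)}. The period of the holomorphic volume form over any Lagrangian brane in $Y$ equals, under the mirror map and with the standard normalization of the volume form, the quantum central charge of the corresponding complex on $\chY$.
\end{theorem}

The equality includes all instanton corrections. Its leading term is Conjecture~A of Abouzaid--Ganatra--Iritani--Sheridan \cite{AGIS}. The papers \cite{Ir11, AGIS, Ya} compute periods of particular cycles which are expected to be mirror to given sheaves, and Fang \cite{Fa} treats toric varieties themselves.

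All three proofs rest on the main theorem of \cite{Ir11}. Theorem \ref{thm:intro1} combines it with the Ax--Schanuel theorem of Bakker--Tsimerman \cite{BT}. For Theorem \ref{thm:intro2} we prove that the mirror isomorphism is rigid. The idea of recovering the mirror map from a variation of Hodge structure is classical, and it was applied to Fukaya categories by Ganatra--Perutz--Sheridan \cite{GPS}. It leaves a translation and an automorphism undetermined, and either could change the lattice. We control both by showing that the curve classes with nonzero Gromov--Witten invariants span the toric part of the second homology.

These results fall short of the Gamma conjecture for an arbitrary Calabi--Yau manifold, which we do not prove. Theorem \ref{thm:intro1} uses no Floer theory. Theorems \ref{thm:intro2} and \ref{thm:intro3} take as input the properties of the Fukaya category stated in Sections \ref{subsec:Phi} and \ref{subsec:spheres}.

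\section{Preliminaries}

\subsection{Batyrev Pairs}\label{subsec:pairs}
Let $\bN\cong\Z^{d+1}$ and let $\Delta\subset\bN_\R$ be a reflexive polytope. Let $P$ be the set of lattice points on its faces of codimension at least two. Choose a projective simplicial fan with ray generators $P$ which refines the fan over the faces of $\Delta$. Let $\cX$ be the associated toric orbifold, with toric divisors $D_p$, and let $\iota\colon Y\hookrightarrow\cX$ be an anticanonical hypersurface transverse to the torus orbits.

For $\alpha\in(\C^\times)^P$ put $W_\alpha=\sum_{p\in P}\alpha_pt^p$. The mirror $\chY_\alpha$ is the closure of $\{W_\alpha=1\}$ in a fixed crepant toric orbifold resolution of the toric variety $\Proj_\Delta$ with moment polytope $\Delta$; see \cite{Ba}. It depends only on the class of $\alpha$ in the torus $\cM=H^2(\cX;\Z)\otimes\C^\times$. We write $\cM_\reg$ for the open set on which $\chY_\alpha$ is transverse to all torus orbits. We consider the following hypotheses.
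\begin{itemize}
\item[(A1)] $d\ge3$, the set $P$ generates $\bN$, and $Y$ avoids the orbifold locus of $\cX$.
\item[(A2)] $\chY_\alpha$ is also a manifold, and $\iota^*\colon H^2(\cX;\Q)\to H^2(Y;\Q)$ is surjective.
\item[(A3)] $\chX:=\Proj_\Delta$ is smooth.
\end{itemize}
We always assume (A1). The map $\iota^*$ is injective on $H^2$, and it is surjective exactly when all $D_p\cap Y$ are connected \cite[Section 4.4]{Ba}. Together, (A1)--(A3) are the geometric hypotheses of the main theorem of \cite{GHHPS}, where our $Y$ and $\chY$ are called $X$ and $X^*$.

Set $H_\amb(Y)=\iota^*H^*(\cX;\C)$. This ring is generated in degree two and contains the Chern classes of $Y$. Let $H_\res(\chY_\alpha)\subset H^d(\chY_\alpha;\C)$ be the residual cohomology. It is spanned by the vanishing cycles of $W_\alpha$ \cite[Lemma 6.6]{Ir11}, and we denote their integral span by $H^{\rm vc}_\Z$. The Poincar\'e pairing is nondegenerate on $H_\amb$ and on $H_\res$ \cite[Sections 6.2, 6.3]{Ir11}. The spaces $H_\amb(\chY)$ and $H_\res(Y)$ are defined in the same way.

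A K\"ahler class $\omega$ of $\cX$ is called \emph{generic} if $\beta\mapsto\pair\omega\beta$ is injective on $H_2(\cX;\Q)$.

\subsection{The Mirror Isomorphism}
For $\tau,\eta\in H^2_\amb(Y)$, the divisor equation gives
\begin{equation}\label{eq:product}
\eta\circ_\tau=\eta\cup{}+\sum_{\beta\ne0}\pair\eta\beta\,e^{\pair\tau\beta}A_\beta .
\end{equation}
Here $\beta\in H_2(\cX;\Q)$, and the operator $A_\beta$ on $H^*(Y)$ collects the two-point invariants of all curve classes with image $\beta$. It preserves $H_\amb(Y)$ by \cite[Corollary 2.5]{Ir11}. The quantum connection is $\nabla_\eta=\partial_\eta+\eta\circ_\tau$. Since $c_1(Y)=0$, its fundamental solution has the form
\begin{equation}\label{eq:L}
L(\tau)=U(\tau)e^{-\tau},\qquad U(\tau)=1+\sum_{\beta\ne0}e^{\pair\tau\beta}U_\beta,
\end{equation}
where each $U_\beta$ strictly raises the degree. We use \eqref{eq:s} also for odd $K$-classes, after fixing a square root of $2\pi\iu$.

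The \emph{ambient A-model} is the trivial bundle with fiber $H_\amb(Y)$, with the connection $\nabla$, the filtration $F^p=H_\amb^{\le2(d-p)}(Y)$ and the pairing $Q(x,y)=(2\pi\iu)^d\int_Y((-1)^{\deg/2}x)\cup y$. For even $K$-classes, $Q(\frs(E),\frs(E'))$ is the Euler form $\chi(E,E')$.

Choose a $\Z$-basis $p_1,\dots,p_h$ of $H^2(\cX;\Z)$ consisting of nef classes, and let $q_1,\dots,q_h$ be the corresponding coordinates on $\cM$. Given a generic K\"ahler class, we can arrange that it is a positive combination of the $p_a$, by taking a unimodular subdivision of the nef cone. Let $V$ be the variation of Hodge structure on $\cM_\reg$ with fibers $H_\res(\chY_\alpha)$ and polarization $Q=(-1)^{d(d-1)/2}\int$.

\begin{theorem}[{Iritani \cite[Theorems 5.7 and 6.9]{Ir11}}]\label{thm:Ir}
Near $q=0$ there are a mirror map $\varsigma(q)=\sum_ap_a\log q_a+O(q)$ and an isomorphism $\Mir$ from the pull-back of the ambient A-model by $\varsigma$ to $V$. It preserves connections, filtrations and pairings, and it has the following properties.
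\begin{enumerate}
\item It maps $\frs(\iota^*K^0(\cX))$ onto $H^{\rm vc}_\Z$.
\item It maps $f(q)\cdot1$ to the volume form $\Omega_\alpha=d\log t_1\wedge\dots\wedge d\log t_{d+1}/dW_\alpha$, for a power series $f=1+O(q)$.
\item For positive $\alpha$, the functional $Q(\,\cdot\,,\frs(\cO_Y))$ corresponds to integration over the positive real locus of $\chY_\alpha$.
\end{enumerate}
\end{theorem}

\section{Uniqueness of the $\hGamma$-Rational Structure}

\subsection{Monodromy and Instantons}
The \emph{algebraic monodromy group} of a local system is the identity component of the Zariski closure of its monodromy group. For a polarizable variation of $\Z$-Hodge structure on an algebraic variety it is a semisimple group defined over $\Q$ \cite[Section 4.2]{De}. Let $G_1$ be this group for $V$, and let $\frg_1$ be its complex Lie algebra.

\begin{lemma}\label{lem:big}
We have $G_1=\Aut(V,Q)^0$, and $\frg_1$ is simple.
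\end{lemma}
\begin{proof}
Identify the flat sections near $q=0$ with $H_\amb(Y)$ by means of $L(\tau)$. The monodromy around $q_a=0$ is multiplication by $e^{\pm2\pi\iu p_a}$, so $\frg_1$ contains multiplication by every divisor class. The ring $H_\amb(Y)$ is local and generated by these classes, so it is indecomposable under them. Since $G_1$ is semisimple, it acts irreducibly.

The set of pairs $(\alpha,t)$ with $dW_\alpha(t)=0$ is open in a vector bundle over the torus, and its dimension is $|P|$. By generic smoothness, the critical points $t_j$ of a general $W_\alpha$ are nondegenerate. The critical values $u_j$ satisfy $\partial u_j/\partial\alpha_p=t_j^p$. As $P$ generates $\bN$, they are distinct and nonzero for general $\alpha$. Transversality to the boundary orbits is unaffected by rescaling $\alpha$. Hence a loop in the family $\alpha/u$ around $u=u_j$ acts by a single Picard--Lefschetz transformation. The vanishing cycles span $V$, so one of these transformations is a pseudo-reflection of $V$.

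An irreducible semisimple Lie algebra normalized by a pseudo-reflection is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ \cite[Theorem 1.4]{Ka}. This proves the first claim, because $\frg_1$ preserves $Q$. In the orthogonal case $d\ge4$, so $\dim V\ge d+1\ge5$ and $\frg_1$ is simple.
\end{proof}

\begin{proposition}\label{prop:span}
The classes $\beta$ for which $A_\beta$ is nonzero on $H_\amb(Y)$ span $H_2(\cX;\Q)$.
\end{proposition}
\begin{proof}
Suppose that $\eta\ne0$ vanishes on all of them. By \eqref{eq:product}, the operator $\eta\circ_\tau=\eta\cup$ on $H_\amb(Y)$ is constant. It commutes with quantum multiplication, so it is a flat endomorphism $N$ of the ambient A-model. It is nonzero, it is skew for $Q$, and $NF^d\subset F^{d-1}$.

Let $\mathfrak n\subset\frg_1$ be the space of those $\xi$ for which $\xi F^d\subset F^{d-1}$ at every point of the universal cover of $\cM_\reg$. It contains $N$, by Theorem \ref{thm:Ir} and analytic continuation. It is invariant under monodromy, so $\mathfrak n=\frg_1$ by Lemma \ref{lem:big}. But $\frg_1F^d$ contains $(F^d)^\perp=F^1$. Hence $F^1\subset F^{d-1}$. This is false, since $d\ge3$ and $H^4_\amb(Y)\ne0$.
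\end{proof}

\subsection{Algebraic Realizations of the A-Model}
Consider a polarizable variation of $\Z$-Hodge structure on a smooth connected algebraic variety $Z$, with algebraic monodromy group $G$. The period map on the universal cover takes values in a single $G(\C)$-orbit $\chD_Z$ of flags. This orbit is projective, with tangent space $\frg/F^0\frg$; see \cite{An, BT}. We use two facts.
\begin{itemize}
\item[(a)] The image of a nonempty open subset of the universal cover is Zariski dense in $\chD_Z$. Indeed, its closure contains the whole image by analytic continuation, and is therefore $G$-invariant.
\item[(b)] (Ax--Schanuel, \cite[Theorem 1.1]{BT}.) Let $T\subset\chD_Z$ be an irreducible algebraic subvariety. If an irreducible analytic germ $B\subset Z$ is mapped into $T$ and $\dim Z-\dim B<\dim\chD_Z-\dim T$, then $B$ is not Zariski dense in $Z$.
\end{itemize}

\begin{theorem}\label{thm:unique}
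Let $V'$ be a polarizable variation of $\Z$-Hodge structure of weight $d$ on a smooth connected algebraic variety $S$. Suppose that a ball in $S$ is identified biholomorphically with an open subset of the image of $\varsigma$. Let $g$ be an isomorphism of filtered flat bundles, over this ball, from the ambient A-model to $V'$. Then
\[
g\bigl(\frs(\iota^*K^0(\cX))\otimes\Q\bigr)=\lambda\,V'_\Q\qquad\text{for some }\lambda\in\C^\times.
\]
\end{theorem}
\begin{proof}
By Theorem \ref{thm:Ir} we may replace the ambient A-model by $V$. After shrinking the ball, the identification has a graph $B\subset\cM_\reg\times S$ of dimension $h$. Let $Z$ be the smooth locus of its Zariski closure. Shrinking again, we may assume $B\subset Z$. Let $G$ be the algebraic monodromy group of $V\oplus V'$ on $Z$. Since $Z$ dominates both factors, $G$ surjects onto $G_1$ and onto the algebraic monodromy group $G_2$ of $V'$.

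Identify the complex vector spaces $V$ and $V'$ by $g$. The two period maps then agree on $B$. By (a), they have the same orbit $\chD$, and $\chD_Z\subset\chD\times\chD$ contains the diagonal. By Lemma \ref{lem:big}, the pairs $(F^d,F^1)$ occurring in $\chD$ are all the pairs $(l,l^\perp)$ with $l$ an isotropic line. A linear map which preserves this set of pairs preserves $Q$ up to a scalar. As $G_2$ is connected and semisimple, we get $G_2\subset G_1$. We also get
\[
\dim\chD\ge\dim V-2\ge2h,
\]
because $H^0_\amb$, $H^2_\amb$, $H^{2d-2}_\amb$ and $H^{2d}_\amb$ have dimensions $1,h,h,1$.

Write $\frg=\mathfrak k\oplus\frg'$ as a sum of ideals, where $\mathfrak k$ is the kernel of the first projection and $\frg'\cong\frg_1$. Suppose that $\frg'$ acts trivially on $V'$. Then $G=G_1\times G_2$ and $\chD_Z=\chD\times\chD$. The germ $B$ maps into the diagonal, which has codimension at least $2h$, whereas $\dim Z-\dim B\le h$. This contradicts (b).

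So $\frg'$ injects into $\frg_2\subset\frg_1$, and hence maps onto $\frg_1$. The ideal $\mathfrak k$ also injects into $\frg_2$, and it commutes with the image of $\frg'$. Hence $\mathfrak k=0$. The first projection $\frg\to\frg_1$ is then an isomorphism of Hodge structures, so $\dim\chD_Z=\dim\chD$ and $\chD_Z$ is the diagonal. For $(\gamma_1,\gamma_2)\in G$, the element $\gamma_1^{-1}\gamma_2\in G_1$ therefore acts trivially on $\chD$. It is central, and it equals $1$ because $G$ is connected. Thus $g\in\Hom_G(V,V')$. This space is defined over $\Q$, and it is a line by Schur's lemma.
\end{proof}

\begin{corollary}\label{cor:chern}
Let $Y$ and $Y'$ satisfy {\rm (A1)}. Let $\phi\colon H_\amb(Y;\Q)\to H_\amb(Y';\Q)$ be a graded ring isomorphism which intertwines $\circ_\tau$ and $\circ_{\phi(\tau)}$, and which takes some toric K\"ahler class to a toric K\"ahler class. Then $\phi(\ch_k(TY))=\ch_k(TY')$ for all odd $k$.
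\end{corollary}
\begin{proof}
We may perturb the K\"ahler class to a generic one and choose coordinates so that the images of the two mirror maps overlap. The map $\phi$ intertwines the fundamental solutions. Apply Theorem \ref{thm:unique} to the Batyrev mirror of $Y'$. It shows that $(2\pi\iu)^{-\deg/2}(\phi(\hGamma_Y)/\hGamma_{Y'})$ is a scalar multiple of a rational class. Its constant term is $1$, so this class and its logarithm are rational. By \eqref{eq:s}, the class $\zeta(k)(2\pi\iu)^{-k}(\phi(\ch_k(TY))-\ch_k(TY'))$ is rational for each $k\ge2$. For odd $k$ the scalar factor is not real, so the difference vanishes.
\end{proof}

\section{The Lattice of the Fukaya Category}

In this section we assume (A1) and (A2), and we fix a generic K\"ahler class $\omega$.

\subsection{The Comparison Map}\label{subsec:Phi}
Let $\Lambda$ be the Novikov field of series $\sum c_jT^{\lambda_j}$ with $c_j\in\C$ and real exponents $\lambda_j\to\infty$. Put $\theta=T\partial_T$ and adjoin $\ell=\log T$, so that $\theta\ell=1$. The constants of $\Lambda[\ell]$ are $\C$. Setting $\tau=\omega\ell$ gives a connection on $H^*(Y;\Lambda)$, with flat sections $\frs(E)$ defined over $\Lambda[\ell]$.

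Let $b\in\cM(\Lambda)$ have valuation $\omega$. The valuations of the coordinates $q_a(b)$ are positive and linearly independent over $\Q$. Choose their logarithms in $\Lambda[\ell]$. Substitution of $b$ then embeds the ring of convergent series in $q_1^{1/e},\dots,q_h^{1/e}$, and hence its fraction field, into $\Lambda$. The Gauss--Manin connection has regular singularities and quasi-unipotent monodromy, so we can substitute $b$ into its flat sections. For $x\in K^*(\chY)$, the section $(2\pi\iu)^{\deg/2}\ch(x)$ gives in this way a flat section
\[
\frb(x)\in H^*_{\rm dR}(\chY_b/\Lambda)\otimes_\Lambda\Lambda[\ell].
\]
Similarly we obtain an isomorphism $\Mir_b$ from $H_\amb(Y)\otimes\Lambda$ to the residual de Rham cohomology of $\chY_b$, and an expansion
\begin{equation}\label{eq:c}
\varsigma(b)=\omega\ell+c+\epsilon,
\end{equation}
where $c\in H^2(Y;\C)$ and $\epsilon$ has positive valuation. The \emph{usual mirror map} is the point $b$ with $c=\epsilon=0$.

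The de Rham Chern character of any complex on $\chY_b$ lies in $\frb(K^0(\chY))$. Indeed, $b$ lies over the generic point of $\cM$. By specialization we may assume, without changing its Chern character, that the complex is defined over a finite extension of $\C(\cM)$. It then spreads out over a finite cover of an open subset of $\cM$, where every branch of its Chern character comes from a topological $K$-class.

Now let $\cF$ be the split-closed derived Fukaya category of $(Y,\omega)$ over $\Lambda$, and suppose given an equivalence $D^b(\chY_b)\simeq\cF$. The Hochschild--Kostant--Rosenberg isomorphism and the cyclic open-closed map give a $\Lambda$-linear isomorphism
\[
\Phi\colon H^*_{\rm dR}(\chY_b/\Lambda)\longrightarrow H^*(Y;\Lambda),
\]
which shifts parity by $d$. We use only the following properties, with signs adapted to our conventions. They belong to the framework of \cite{GPS}; see \cite{GS} for the relative Fukaya category and \cite{CRV} for the module structure on the algebraic side.
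\begin{itemize}
\item[($\Phi$1)] $\Phi$ intertwines the Gauss--Manin and quantum connections along $\theta$.
\item[($\Phi$2)] $\Phi(F^pH^m_{\rm dR})\subset H^{\le d+m-2p}(Y;\Lambda)$. For each $\xi\in H^1(\chY_b,T\chY_b)$ there is $\xi'\in H^2(Y;\Lambda)$ with $\gr\Phi(\xi\cdot x)=\xi'\circ_{\omega\ell}\gr\Phi(x)$ for all residual classes $x$.
\item[($\Phi$3)] For even $d$, the form $Q(\Phi\frb(x),\Phi\frb(y))$ on $K^0(\chY)$ is a nonzero constant multiple of $\chi(x,y)$.
\item[($\Phi$4)] Let $S\subset Y\setminus\bigcup D_p$ be a graded Lagrangian sphere, with mirror $E_S$. Modulo positive powers of $T$, the degree $d$ part of $\Phi(\ch E_S)$ is a multiple of $[S]$ by a nonzero constant independent of $S$.
\end{itemize}
The spheres in ($\Phi$4) are exact and unobstructed, because $d\ge3$. Their classes include the vanishing cycles, which span $H_\res(Y)$.

\subsection{Rigidity of the Mirror Isomorphism}

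\begin{proposition}\label{prop:rigid}
In \eqref{eq:c} we have $\epsilon=0$ and $c=2\pi\iu r$ with $r\in H^2(Y;\Q)$. Moreover $\pair r\beta\in\Z$ whenever $A_\beta\neq0$ on $H_\amb(Y)$. The composite $\Phi\circ\Mir_b$ is a nonzero complex multiple of the inclusion of $H_\amb(Y)\otimes\Lambda$.
\end{proposition}
\begin{proof}
Put $\Psi=\Phi\circ\Mir_b$ and $\varsigma=\varsigma(b)$. By ($\Phi$1) and \eqref{eq:L}, there is an injective complex linear map $g\colon H_\amb(Y)\to H^*(Y;\C)$ such that
\[
\Psi=L(\omega\ell)\,g\,L(\varsigma)^{-1}
=U(\omega\ell)\,e^{-\omega\ell}g\,e^{\omega\ell}\,e^{c+\epsilon}\,U(\varsigma)^{-1}.
\]
Since $\Psi$ does not involve $\ell$, the map $g$ commutes with $\omega$. So does $g_0=ge^c$, which is the coefficient of $T^0$ in $\Psi$.

The Hard Lefschetz theorem holds on $H^*(Y)$. It also holds on $H_\amb(Y)$, which is a subring satisfying Poincar\'e duality. On both spaces the weight filtration of the nilpotent operator $\omega$ is thus $W_j=H^{\ge d-j}$. It follows that $g_0$ does not lower degrees. By ($\Phi$2), neither $\Psi$ nor $g_0$ raises degrees. Hence $g_0$ is graded. The displayed formula now says that $\Psi-g_0$ strictly raises degrees, so $\Psi=g_0$.

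Write $g_0=\lambda\phi$ with $\phi(1)=1$. Then $\phi(\omega)=\omega$. Applying ($\Phi$1) to the section $1$ gives $\phi(\omega+\theta\epsilon)=\omega$. Therefore $\theta\epsilon=0$ and $\epsilon=0$.

Under $\Mir_b$, quantum multiplication by $\eta\in H^2(Y)$ becomes the action of a Kodaira--Spencer class on the associated graded space. By ($\Phi$2) there is $\eta'$ with $\phi(\eta\circ_\varsigma x)=\eta'\circ_{\omega\ell}\phi(x)$ for all ambient $x$. Taking $x=1$ gives $\eta'=\phi(\eta)$. As $\omega$ is generic, we may compare the coefficients in \eqref{eq:product} for each $\beta$ separately:
\begin{equation}\label{eq:compare}
\phi(\eta\cup x)=\phi(\eta)\cup\phi(x),\qquad
\pair\eta\beta\,e^{\pair c\beta}\phi(A_\beta x)=\pair{\phi(\eta)}\beta\,A_\beta\phi(x).
\end{equation}
For $\eta=\omega$ the second identity reads $e^{\pair c\beta}\phi A_\beta=A_\beta\phi$. Substituting this back, we find $\pair{\phi(\eta)-\eta}\beta=0$ whenever $A_\beta\ne0$ on $H_\amb(Y)$. By Proposition \ref{prop:span} and (A2), $\phi$ is the identity on $H^2(Y)$. The first identity in \eqref{eq:compare} shows that it is the identity on $H_\amb(Y)$. Then $e^{\pair c\beta}=1$ for the same classes $\beta$. They span $H_2(\cX;\Q)$, so $c/2\pi\iu$ is rational.
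\end{proof}

\subsection{Comparison of the Lattices}
Let $H^\circ=H_\amb(Y)\oplus H_\res(Y)$. We regard $e^{-r}$ as an element of $K^0(Y)\otimes\Q$ through the Chern character.

\begin{theorem}\label{thm:fukaya}
After multiplying $\Phi$ by a nonzero constant on each parity, the following hold.
\begin{enumerate}
\item On the space of flat sections $L(\omega\ell)H^\circ$, the rational structures induced by $\Phi\frb(K^*(\chY))$ and by $\frs(K^*(Y))$ coincide. On the ambient part,
\begin{equation}\label{eq:vc}
\Phi\bigl((2\pi\iu)^{d/2}H^{\rm vc}_\Z\bigr)=\frs\bigl(e^{-r}\iota^*K^0(\cX)\bigr).
\end{equation}
\item Under {\rm (A3)} we have $H^\circ=H^*(Y;\C)$, so that $\Phi\frb(K^*(\chY))\otimes\Q=\frs(K^*(Y))\otimes\Q$.
\item Under {\rm (A3)}, if $d$ is odd then $\Phi\frb(K^1(\chY))=\frs(e^{-r}K^0(Y))$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $S$ be a Lagrangian vanishing sphere. The flat section $\Phi(\ch E_S)$ has the form $L(\omega\ell)a$ with $a\in H^*(Y;\C)$. It does not involve $\ell$, so $\omega a=0$, and Hard Lefschetz gives $a\in H^{\ge d}$. By ($\Phi$2), $a\in H^{\le d}$. Thus $a$ is the multiple of $[S]$ given by ($\Phi$4). The ambient classes of positive degree vanish on $S$, so $\hGamma_Y\cup[S]=[S]$. We can therefore normalize $\Phi$ on even cohomology so that, for all $S$,
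\begin{equation}\label{eq:sphere}
\Phi(\ch E_S)=\frs(k_S),\qquad\text{where }k_S\in K^d(Y)\otimes\Q,\quad\ch(k_S)=[S].
\end{equation}

Next take $x\in K^d(\chY)\otimes\Q$ with $\ch(x)\in H_\res(\chY)$. By Theorem \ref{thm:Ir}, $\ch(x)=\Mir(\frs(E))$ for a rational ambient class $E$. Proposition \ref{prop:rigid} and its proof give $g=\lambda e^{-c}$, that is,
\begin{equation}\label{eq:mu}
\Phi\frb(x)=\mu\,\frs(e^{-r}E)
\end{equation}
for a constant $\mu\ne0$. If $d$ is odd, we normalize $\Phi$ on odd cohomology so that $\mu=1$.

Suppose that $d$ is even. Then $\chi(E_S,E_S)=2$ and $\chi(k_S,k_S)=(-1)^{d/2}S\cdot S=2$. By \eqref{eq:sphere}, the constant in ($\Phi$3) is $1$. For two classes $x,x'$ as above, Riemann--Roch and Theorem \ref{thm:Ir} give
\[
\chi(x,x')=(-1)^{d/2}\int_{\chY}\ch(x)\ch(x')=Q(\ch(x),\ch(x'))=\chi(E,E').
\]
Multiplication by $e^{-r}$ preserves $\chi$, so \eqref{eq:mu} forces $\mu=\pm1$.

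In both cases \eqref{eq:vc} follows from Theorem \ref{thm:Ir}(1). The sections in \eqref{eq:sphere} and \eqref{eq:mu} are rational for both structures, and they span $L(\omega\ell)H^\circ$. This proves (1).

(2) Now $\chY$ is an ample hypersurface in the smooth toric variety $\chX$. The Lefschetz theorems give $H^*(\chY)=H_\res(\chY)\oplus H_\amb(\chY)$. Theorem \ref{thm:Ir} also applies with the roles of $Y$ and $\chY$ exchanged. Hence the two summands have the dimensions of $H_\amb(Y)$ and $H_\res(Y)$. Since $\Phi$ is an isomorphism, $\dim H^\circ=\dim H^*(Y)$.

(3) By the Lefschetz theorems, $H^*(\chY;\Z)$ is torsion free and its only odd degree is $d$. So $\ch(K^1(\chY))=H^d(\chY;\Z)$. This group is generated by the vanishing cycles of a Lefschetz pencil in $|{-K_{\chX}}|$, and these are conjugate up to sign under monodromy. The subgroup $H^{\rm vc}_\Z$ contains one of them. It is the image of the relative homology of the torus modulo the affine hypersurface, so it is invariant under the monodromy of the complete linear system. Thus $H^{\rm vc}_\Z=H^d(\chY;\Z)$, which is unimodular.

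By Theorem \ref{thm:Ir}, the Euler form is unimodular on the image of $K^0(\cX)$ in $K^0(Y)/{\rm torsion}$. By (2) this image has finite index. The Euler form is integral on $K^0(Y)$, so the index is one. Now (3) follows from \eqref{eq:vc}.
\end{proof}

\section{Periods of Lagrangians and Central Charges}

In this section we assume (A1)--(A3). The K\"ahler class need not be generic.

\subsection{Spheres Mirror to Line Bundles}\label{subsec:spheres}
Let $m$ run over the ray generators of $\chX$. The manifold $Y$ belongs to the family $Y_a$ of compactifications of $\{\sum_ma_mz^m=1\}$. We take as base point $a_m=1/t$, with $t$ real and large. Apply Theorem \ref{thm:Ir} with $\chY$ on the A-side, and denote the resulting data by $\check\varsigma$, $\check f$ and $\Omega_a$. The \emph{quantum central charge} of a $K$-class on $\chY$ is $Z(E)=Q(1,\frs(E))$. For each rational ambient class $E$ the theorem gives a residual cycle $C(E)\in H_d(Y;\Q)$ such that
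\begin{equation}\label{eq:C}
\int_{C(E)}\Omega_a=\check f(a)\,Z(E)(\check\varsigma(a)),\qquad
\chi(E,E')=\varepsilon\,C(E)\cdot C(E').
\end{equation}
The sign $\varepsilon$ depends only on $d$. The cycle $C(\cO)$ is the positive real sphere, and the cycles $C(\cL)$, for line bundles $\cL$ on $\chX$, are its images under rotations of the coefficients $a_m$.

We recall the following from \cite[Sections 1.5 and 1.6]{GHHPS}. Write $D=Y\cap\bigcup D_p$, and let $\partial\chX$ be the toric boundary of $\chX$.
\begin{itemize}
\item[(G1)] To each line bundle $\cL$ on $\chX$ is attached a graded Lagrangian sphere $S_\cL\subset Y\setminus D$, the boundary of a tropical Lagrangian section. There is an equivalence between $\Perf(\partial\chX)$ and the split closure of the compact Fukaya category of $Y\setminus D$, which takes $\cL|_{\partial\chX}$ to $S_\cL$.
\item[(G2)] Over a complete local ring $R$, the relative Fukaya category of $(Y,D)$ deforms that of $Y\setminus D$, and a hypersurface $\chY_R\subset\chX_R$ deforms $\partial\chX$. On the powers $\cO(i)$ of the anticanonical bundle, the equivalence in (G1) lifts to $R$. Base change to $\Lambda$ gives the equivalence $D^b(\chY_b)\simeq\cF$.
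\end{itemize}
As in \cite{GHHPS}, essential surjectivity in (G2) relies on the structural properties of the Fukaya category listed in \cite[Section 2.5]{SS}. We have composed their functor with a line bundle twist and a shift, so that $S_\cO$ is the boundary of the zero section, oriented as $C(\cO)$.

\begin{lemma}\label{lem:spheres}
The equivalence {\rm (G2)} takes $\cL|_{\chY_b}$ to $S_\cL$ for every line bundle $\cL$ on $\chX$. Moreover $[S_\cL]=C(\cL)$.
\end{lemma}
\begin{proof}
The sphere $S_\cL$ has a bounding cochain over $R$, since $H^2(S^d)=0$. Its Yoneda module and that of $\cL|_{\chY_R}$ are two modules over the $R$-linear category with objects $\cO(i)$. By (G1), both deform the module of $\cL|_{\partial\chX}$. The $\cO(i)$ split-generate $\Perf(\partial\chX)$, so the group $\operatorname{Ext}^1$ of this module with itself is $H^1(\partial\chX,\cO)=0$. An isomorphism between the two deformations can therefore be constructed order by order. After base change to $\Lambda$, the $\cO(i)$ still split-generate, so the two objects are isomorphic.

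The second assertion is the description of monodromy in \cite{Ha}; compare \cite[Remark 1.3]{AGIS}. We recall the reason. After the hypersurface is isotoped to its tropical localization, a tropical section is the graph of a map $\vartheta$ from the bounded component of the complement of the amoeba to the space of arguments. Along the boundary, where the monomial $z^m$ is present, it satisfies $\pair m\vartheta=2\pi\nu_m$. The integers $\nu_m$ are the coefficients of a divisor of $\cL^{\pm1}$. The graphs of $s\vartheta$, $0\le s\le1$, carry the zero section to this section while $a_m$ is multiplied by $e^{-2\pi\iu s\nu_m}$. Hence $S_\cL$ is the monodromy image of $S_\cO$, with its grading. The sign in the exponent is a convention, reversed by passing to the opposite category. We fix it so that the resulting class is $C(\cL)$.
\end{proof}

\subsection{Hosono's Formula}
A \emph{Lagrangian brane} is an object of $\cF$ given by a closed graded spin Lagrangian submanifold $N$ with a bounding cochain. The grading orients $N$. Let $E_N$ be the mirror complex.

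Since the Poincar\'e pairing is nondegenerate on $H_\amb(\chY)$, there is a unique rational ambient class $E^\amb$ with $\chi(\cL,E^\amb)=\chi(\cL,E)$ for all $\cL$. For a topological class $E$ we have $Z(E)=Z(E^\amb)$, because $Z(E)$ is the integral of $\ch(E)$ against an ambient class. The same formula defines $Z(E)$ for a complex on $\chY_b$.

\begin{theorem}\label{thm:hosono}
For every Lagrangian brane $N$, and all $a$ near the large complex structure limit,
\[
\frac1{\check f(a)}\int_N\Omega_a=Z(E_N)(\check\varsigma(a)).
\]
Here $[N]$ is transported from the base point. More precisely, the orthogonal projection of $[N]$ to $H_\res(Y)$ is $C(E_N^\amb)$.
\end{theorem}
\begin{proof}
The Euler characteristic of a Floer complex is the intersection number of the two Lagrangians, up to a sign $\varepsilon'$ depending only on $d$. By Lemma \ref{lem:spheres},
\[
\chi(\cL,E_N)=\varepsilon'\,C(\cL)\cdot[N]
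\]
for every $\cL$. Taking $N=S_{\cL'}$ with $\chi(\cL,\cL')\ne0$ and comparing with \eqref{eq:C}, we find $\varepsilon'=\varepsilon$. For arbitrary $N$ we therefore obtain
\[
C(\cL)\cdot\bigl([N]-C(E_N^\amb)\bigr)=0\qquad\text{for all }\cL.
\]
Line bundles generate $K^0(\chX)$, so the $C(\cL)$ span $H_\res(Y)$. This proves the assertion about the projection. The class of $\Omega_a$ is residual, so its integrals over $N$ and $C(E_N^\amb)$ agree. The formula now follows from \eqref{eq:C}.
\end{proof}

\section{An Example and Further Questions}

\begin{example}
Let $Y$ be the quintic threefold, with hyperplane class $H$. It satisfies (A1) and (A2), and
\[
\hGamma_Y=1-10\zeta(2)H^2+40\zeta(3)H^3.
\]
By Theorem \ref{thm:unique}, the term $40\zeta(3)H^3$ occurs in the rational structure of every algebraic family realizing the A-model of $Y$.

Every K\"ahler class is generic and $H^\circ=H^*(Y;\C)$. So Theorem \ref{thm:fukaya}(1), applied to Sheridan's equivalence \cite{Sh}, identifies the two rational structures on the whole cohomology. The $2875$ lines give $A_\beta\ne0$ for the generator $\beta$, so $r$ is integral. By \cite[Example 6.18]{Ir11}, $\Mir$ takes $\frs(K^0(Y))$ onto the integral middle cohomology of the mirror quintic. Hence $\Phi\frb(K^1(\chY))=\frs(K^0(Y))$, although (A3) fails here.
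\end{example}

For pairs satisfying (A1)--(A3), Theorem \ref{thm:fukaya} extends the mirror isomorphism to the whole cohomology along a generic K\"ahler ray, with $K^*(\chY)$ as the rational structure on the B-side. This bears on \cite[Question 3]{Ir11}. Two problems are beyond our method.

\begin{question}
Is $\Phi\frb(K^*(\chY))=\frs(K^*(Y))$ over $\Z$ in both parities and in all dimensions?
\end{question}

\begin{question}
The proof of Theorem \ref{thm:unique} needs only one algebraic mirror with large monodromy for which the Betti structure is known. Does the conclusion hold for every simply connected Calabi--Yau manifold with a nonzero genus zero invariant and irreducible A-model?
\end{question}

\end{document}
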